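\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{clm}[lem]{Claim}
\newtheorem{obs}[lem]{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\lm}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\var}{\mathrm{var}\,}
\newcommand{\step}[1]{\medskip\noindent\underline{\textbf{Step #1:}}}

\title{Persistence of Gaussian stationary processes:\\ a variational formula and the conditioned process}
\author{Claude}
\date{Autonomous unpublished manuscript}

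\begin{document}
\maketitle

\begin{abstract}
We prove a variational formula which determines, on the exponential scale, the persistence probability of every continuous Gaussian stationary process on $\Z^d$ or $\R^d$. In dimension one it yields a necessary and sufficient spectral condition for the existence of non-trivial persistence exponents at all levels. We then find the limit of the process conditioned to persist. It is a unique ergodic process when the spectral density at the origin is finite and positive. On the lattice, when the density vanishes at the origin and is positive almost everywhere, it consists of independent exponential variables.
\end{abstract}

\section{Introduction}

\subsection{General introduction}

A Gaussian stationary process (GSP) \emph{persists} above a level if it stays above that level throughout a long interval. In 1962 Slepian \cite{Slep} asked which features of the covariance govern the probability of this event, and predicted exponential decay for a wide class of processes.

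Feldheim, Feldheim and Nitzan \cite{FFN} showed that the order of the decay can be read from the spectral measure near the origin. It is slower than exponential if the spectrum explodes there, exponential if the spectrum is bounded above and below, and faster if it vanishes (see also \cite{FFJNN}). Feldheim, Feldheim and Mukherjee \cite{FFM} then proved that, in dimension one, a positive spectral density at the origin suffices for the existence of a \emph{persistence exponent}. Earlier this was known for non-negatively correlated, Markov and finitely dependent processes \cite{DM,AMZ}. For exploding spectrum, Feldheim, Feldheim and Muirhead \cite{FFMu} recently found sharp asymptotics together with the shape of the conditioned field, extending the theory of entropic repulsion for the free field \cite{BDZ}.

These works leave three questions.
\begin{itemize}
\item What is the exponential rate for a general spectral measure, and exactly when does it converge?
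\item If the spectrum does not explode, what does the process look like given that it persists?
\item Do exponents exist for two-sided barriers, as conjectured in \cite{FFM}, and in higher dimensions?
\end{itemize}
The second question is the extreme case of a problem raised in \cite{FFP} on processes conditioned to have atypically few zeros. To our knowledge it was open even for the sinc kernel. That process has entire sample paths and correlations which are neither summable nor of one sign, so it has no useful Gibbs description and no monotonicity. The large deviation principles of \cite{DV,BD} do not apply either, as they need a continuous spectral density.

We address all three questions by one method. The entropy of the conditioned law splits into the cost of its mean and the cost of its centered part. We show that the second cost is subadditive for \emph{every} covariance. It therefore behaves like a local free energy, and the long-range dependence acts only through the mean.

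\subsection{Mathematical overview and discussion}

Let $T\in\{\Z^d,\R^d\}$. A GSP $f:T\to\R$ is always centered, almost surely continuous and not identically zero. Its covariance and spectral measure are
\[
r(t)=\E[f(0)f(t)]=\int e^{-i\lm\cdot t}\,d\rho(\lm),\qquad d\rho=w(\lm)\,d\lm+d\rho_s,
\]
where $\rho_s$ is singular and $\lm$ ranges over $[-\pi,\pi]^d$ or $\R^d$. Integrals over $\Z^d$ are sums. For $N\in\N$ put $D_N=[0,N)^d\cap T$. For a closed interval $J$ with endpoints $-\infty<a<b\le\infty$, let
\[
P_J(N)=\Pro\big(f\in J\text{ on }D_N\big),\qquad \theta_J=-\lim_{N\to\infty}N^{-d}\log P_J(N),
\]
when the limit exists. For $J=[\ell,\infty)$ we write $P_\ell$ and $\theta_\ell$.

We say that $\rho$ has \emph{intensity $\si\in[0,\infty)$ at the origin} if the measures $N^d\rho(\,\cdot\,/N)$ converge vaguely to $(2\pi)^{-d}\si\,d\lm$. For $d=1$ this means that $\rho([-s,s])/2s\to\si/2\pi$ as $s\to0$. If $r$ is integrable, then $\si=\int r$.

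A \emph{test function} is a bounded Lipschitz function of the values of a path at finitely many points. Processes $Z_N$ \emph{converge in the bulk} to $Z$ if, for every test function $\psi$,
\[
N^{-d}\int_{D_N}\big|\E\psi(Z_N(x+\cdot))-\E\psi(Z)\big|\,dx\longrightarrow0 .
\]
That is, the finite-dimensional laws converge around all points outside a set of volume $o(N^d)$.

Here is a one-dimensional summary of our results.

\begin{thm}\label{thm: main}
Let $f$ be a GSP over $\Z$ or $\R$.
\begin{enumerate}[{\rm (i)}]
\item The exponent $\theta_\ell$ exists in $(0,\infty)$ for every $\ell\in\R$ if and only if $w\not\equiv0$ and $\rho$ has intensity $\si\in(0,\infty)$ at the origin. In this case
\begin{equation}\label{eq: theta}
\theta_\ell=\min_{m>0}\Big\{\frac{(\ell+m)^2}{2\si}+F(m)\Big\},
\end{equation}
where $F$ is a strictly convex function which depends only on $w$.
\item Under the same condition, $f$ conditioned on $\{f\ge\ell\text{ on }D_N\}$ converges in the bulk to an ergodic stationary process. The limit depends only on $(w,\si,\ell)$, and its mean is $\si\,d\theta_\ell/d\ell$.
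\item Over $\Z$, suppose that $\si=0$ and $w>0$ almost everywhere. Then $f$, conditioned on $\{f\ge0\text{ on }D_N\}$ and divided by its conditional mean, converges in the bulk to a sequence of independent standard exponential variables.
\end{enumerate}
\end{thm}

The existence of $\theta_\ell$ in (i) is the main theorem of \cite{FFM}, proved there under a logarithmic moment assumption. The converse, the formula and parts (ii), (iii) are new as far as we know. All statements except the converse hold in every dimension.

Formula \eqref{eq: theta} answers Slepian's question in the exponential regime. The origin contributes one number, the density $w$ contributes one function of one variable, and the rest of the spectrum contributes nothing. By (ii), the singular component even disappears from the conditioned paths. Part (ii) covers the sinc kernel and the Bessel kernel $J_0$, whose density is unbounded. Part (iii) is a universality statement: no rate of vanishing is assumed, and the limit retains no trace of the covariance.

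Our main tool is a variant of the correlation inequality of Nakamura and Tsuji \cite{NT}, which extends Royen's theorem \cite{Roy} to centered convex sets. The idea of centering by an exponential tilt in order to apply such an inequality to orthant probabilities appears in Bakshi \cite[Sec.~4]{Bak}, who credits Mulgund. Smoothing by convolution, and the low-rank treatment of singular spectrum, follow \cite{FFM}. Displacement convexity was used to prove uniqueness of an infinite-volume minimizer, for the log-gas, in \cite{EHL}.

\subsection{Outline of the paper}

Section \ref{sec: results} states the results in full, and Section \ref{sec: prelim} collects tools. The variational formula is proved in Section \ref{sec: var} and applied to exponents in Section \ref{sec: exp}. Sections \ref{sec: cond} and \ref{sec: van} treat the conditioned process for $\si>0$ and $\si=0$. Section \ref{sec: corr} proves the correlation inequality.

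\section{Results}\label{sec: results}

\subsection{The variational formula}

Let $\g$ be the underlying Gaussian measure, and let $H(\nu)$ be the relative entropy of a law $\nu$ with respect to $\g$. We call $\nu$ \emph{centered} if all the underlying Gaussian variables have mean zero under $\nu$. The \emph{centered cost} of an event $K$ is
\[
\cC(K)=\inf\{H(\nu):\ \nu\text{ is centered},\ \nu(K)=1\}.
\]
For $m$ in the interior of $J$, define
\begin{equation}\label{eq: F}
F_J(m)=\lim_{N\to\infty}N^{-d}\,\cC\big(f+m\in J\text{ on }D_N\big),
\end{equation}
and put $F_J(m)=\infty$ for all other $m$. We write $F=F_{[0,\infty)}$, so that $F_{[\ell,\infty)}(m)=F(m-\ell)$. Let $\|h\|_\rho$ be the Cameron--Martin norm: $\|h\|_\rho=\|\varphi\|_{L^2(\rho)}$ if $h$ is the Fourier transform of $\varphi\,d\rho$. Set
\[
V_J(N)=\inf_h\Big\{\frac12\|h\|_\rho^2+\int_{D_N}F_J(h(t))\,dt\Big\}.
\]
For $\ep$ of either sign, $J_\ep$ denotes the closed interval with endpoints $a-\ep$ and $b+\ep$.

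\begin{thm}[variational formula]\label{thm: var}
Let $f$ be any GSP over $\Z^d$ or $\R^d$. The limit in \eqref{eq: F} exists and equals the infimum over $N$. It is convex in $m$ and depends on $\rho$ only through $w$. For every small $\ep>0$ there is $R\in\N$ such that, for all large $N$,
\[
V_{J_\ep}(N-R)-\ep N^d\ \le\ -\log P_J(N)\ \le\ V_{J_{-\ep}}(N+R)+\ep N^d .
\]
\end{thm}

\subsection{Exponents}

\begin{prop}[existence and value]\label{prop: exist}
If $\rho$ has intensity $\si\in(0,\infty)$ at the origin, then $\theta_J$ exists for every $J$, and
\[
\theta_J=\inf_m\Big\{\frac{m^2}{2\si}+F_J(m)\Big\}.
\]
\end{prop}

\begin{prop}[the function $F$]\label{prop: F}
If $w\equiv0$, then $F=0$ on $(0,\infty)$. Otherwise $F$ is strictly convex and decreases from $F(0+)=\infty$ to $F(\infty)=0$. If $\widetilde w\ge w$, with strict inequality on a set of positive measure, then the corresponding functions satisfy $\widetilde F>F$ on $(0,\infty)$.
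\end{prop}

For finite intensity, these settle two conjectures from \cite[Sec.~1.1]{FFM}. Two-sided barrier exponents exist. Adding to $\rho$ a measure of zero intensity leaves $\theta_\ell$ unchanged only if that measure is singular.

\begin{prop}[necessity]\label{prop: nec}
Let $d=1$. If $\theta_\ell$ exists in $(0,\infty)$ for every $\ell$, then $w\not\equiv0$ and $\rho$ has intensity $\si\in(0,\infty)$ at the origin.
\end{prop}

\subsection{The conditioned process}

\begin{thm}[positive intensity]\label{thm: cond}
Let $f$ be a GSP over $\Z^d$ or $\R^d$ with $w\not\equiv0$. There is a family $(Q_m)_{m>0}$ of non-negative ergodic stationary processes, depending only on $w$ and satisfying $\E Q_m(0)=m$, with the following property. If $\rho$ has intensity $\si\in(0,\infty)$ at the origin, then $f$ conditioned on $\{f\ge\ell\text{ on }D_N\}$ converges in the bulk to $\ell+Q_m$, where $m$ is the minimizer in \eqref{eq: theta}.
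\end{thm}

\begin{thm}[zero intensity]\label{thm: van}
Let $f$ be a GSP over $\Z^d$ with $w>0$ almost everywhere and intensity $0$ at the origin. Let $f_N$ be $f$ conditioned on $\{f\ge0\text{ on }D_N\}$. Then $f_N/\E f_N$ converges in the bulk to a field of independent standard exponential variables.
\end{thm}

Over $\Z$ we can also compute $\E f_N$, and $\log P_0(N)$ up to $o(N)$. For $\al>0$ let
\[
\kappa_\al=\sup_U\Big\{\int_0^1\log U-\frac12\cE(U)\Big\},\qquad \cE(U)=\frac1{2\pi}\int_\R|\lm|^\al|\widehat U(\lm)|^2\,d\lm,
\]
where $U$ ranges over non-negative functions in $L^2(\R)$ vanishing outside $[0,1]$.

\begin{prop}[vanishing spectrum over $\Z$]\label{prop: two}
Let $T=\Z$, $\si=0$ and $\log w\in L^1$. Put $s^2=\exp\big(\frac1{2\pi}\int_{-\pi}^\pi\log(2\pi w)\big)$. Then
\begin{equation}\label{eq: szego}
-\log P_0(N)=\frac N2\log(2\pi s^2)+\max_{u:D_N\to(0,\infty)}\Big\{\sum\log u-\frac12\var\Big(\sum uf\Big)\Big\}+o(N).
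\end{equation}
Suppose in addition that $\rho_s$ vanishes near $0$ and that $2\pi w(\lm)\sim c|\lm|^\al$ as $\lm\to0$, with $c,\al>0$. Then
\[
-\log P_0(N)=\frac\al2N\log N+\Big(\frac12\log\frac{2\pi s^2}{c}+\kappa_\al\Big)N+o(N).
\]
The supremum $\kappa_\al$ is attained at a unique function $U_\al$, and $c^{-1/2}N^{\al/2}U_\al(x/N)f_N(x)$ converges in the bulk to independent standard exponential variables. Here $U_\al(x/N)$ stands for the average of $U_\al$ over $[\frac xN,\frac{x+1}N]$.
\end{prop}

This applies, for instance, to fractional Gaussian noise with Hurst index below $\frac12$. For the increments of an i.i.d.\ sequence we have $\al=2$, $c=s=1$ and $P_0(N)=1/(N+1)!$. Hence $\kappa_2=-1-\frac12\log2\pi$, which is attained by $U_2=\Phi'\circ\Phi^{-1}$, with $\Phi$ the normal distribution function.

Theorem \ref{thm: main} follows from Propositions \ref{prop: exist}--\ref{prop: nec} and Theorems \ref{thm: cond}, \ref{thm: van}. For the mean in part (ii), note that \eqref{eq: theta} is differentiable in $\ell$ with derivative $(\ell+m)/\si$.

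\subsection{Limitations}

Theorem \ref{thm: var} has an error of order $\ep N^d$, so it does not resolve sub-exponential decay. Proposition \ref{prop: nec} uses arbitrarily low levels, and we do not know whether one level suffices. For $\si=0$ we do not identify the conditioned process in continuous time, nor when $w$ vanishes on a set of positive measure.

\subsection{A correlation inequality}

For a random variable $U$ with values in $[0,\infty]$, put
\[
\cC(U)=\inf\Big\{H(\nu)+\int U\,d\nu:\ \nu\text{ is centered}\Big\}.
\]
We identify an event $K$ with the function equal to $0$ on $K$ and $\infty$ elsewhere. Call $U$ \emph{elementary} if it is a lower semicontinuous convex function of finitely many Gaussian variables which vanishes near the origin. Call it \emph{admissible} if it is an increasing limit of elementary functions.

\begin{thm}[subadditivity]\label{thm: sub}
If $U_1,U_2$ are admissible, then $\cC(U_1+U_2)\le\cC(U_1)+\cC(U_2)$. In particular, $\cC(K_1\cap K_2)\le\cC(K_1)+\cC(K_2)$ for admissible events.
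\end{thm}

A symmetric event has $\cC(K)=-\log\g(K)$, so for such events this is Royen's inequality.

\section{Preliminaries}\label{sec: prelim}

\subsection{Notation}

We take $\g$ to be the standard product measure on $\R^\N$, so that Gaussian variables have the form $\langle e,\om\rangle$ with $e\in\ell^2$. The norm of $\ell^2$ is $|\cdot|$. A continuous Gaussian process is a series $Z(t,\om)=\sum\om_j\psi_j(t)$, which converges locally uniformly on a linear subspace of full measure containing $\ell^2$. In these terms $\|h\|_\rho=\min\{|k|:f(\cdot,k)=h\}$.

We write $\oplus$ for an independent sum and decompose $f=X\oplus Y$, where $X$ has spectral density $w$ and $Y$ has spectral measure $\rho_s$. Thus $X=q*\xi$, with $q\in L^2(T)$ and $\xi$ a white noise. For a continuous function $h$, let
\[
\cC_Z(N,J,h)=\cC(Z+h\in J\text{ on }D_N),\qquad h_R(x)=R^{-d}\int_{x+D_R}h .
\]
The event here is admissible if $h$ maps $D_N$ into the interior of $J$. Note that $\|h_R\|_\rho\le\|h\|_\rho$. We write $y_\pm=\max(\pm y,0)$.

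\subsection{Entropy and Gaussian inequalities}

We use four standard properties of entropy.
\begin{enumerate}[(H1)]
\item The chain rule holds. In particular, the entropies of the marginals of $\nu$ on $\g$-independent families of variables add up to at most $H(\nu)$.
\item A law $\mu$ of finite entropy has a mean $k\in\ell^2$. Its centered translate $\mu^\circ$ satisfies $H(\mu)=\frac12|k|^2+H(\mu^\circ)$.
\item A sequence of laws of bounded entropy has a subsequence whose densities converge weakly in $L^1(\g)$. Along it the means converge, while $H(\nu)$ and $\int U\,d\nu$, for $U\ge0$, are lower semicontinuous.
\item Two laws $\nu,\nu'$ of finite entropy have a coupling $(\om,\om')$ for which the law $\bar\nu$ of $(\om+\om')/2$ satisfies
\[
H(\bar\nu)+\tfrac18\E|\om-\om'|^2\le\tfrac12H(\nu)+\tfrac12H(\nu').
\]
\end{enumerate}
Property (H4) is displacement convexity \cite{McC}. It passes from $\R^n$ to $\R^\N$ by taking a weak limit of couplings.

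The least entropy of a law supported on $K$ is $-\log\g(K)$, and it is attained by conditioning. So (H2) gives
\begin{equation}\label{eq: split}
-\log P_J(N)=\inf_h\Big\{\frac12\|h\|_\rho^2+\cC_f(N,J,h)\Big\}.
\end{equation}
If $P_J(N)>0$, the infimum is attained at the conditional mean, and the centered cost is then attained by the centered conditioned law.

Royen's inequality \cite{Roy} states that $\int p_1p_2\,d\g\ge\int p_1\,d\g\int p_2\,d\g$ for even log-concave $p_1,p_2$. We also use Anderson's inequality, and Pr\'ekopa's theorem that marginals of log-concave functions are log-concave.

Call a law \emph{tame} if it is centered and $\E\langle e,\om\rangle^2\le|e|^2$ for all $e\in\ell^2$. Suppose that a law has a log-concave density with respect to $\g$, depending on finitely many variables. By Brascamp and Lieb \cite[Thms.~4.1, 5.1]{BL}, its centered translate is tame and satisfies
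\begin{equation}\label{eq: BL}
\E\langle e,\om\rangle^4\le3|e|^4,\qquad \var\psi\le\mathrm{Lip}(\psi)^2
\end{equation}
for bounded Lipschitz functions $\psi$ of finitely many orthonormal variables. By approximation, the same holds for $\g$ conditioned on a countable intersection of half-spaces.

\subsection{The centered cost}

\begin{lem}\label{lem: cost}
\begin{enumerate}[{\rm (a)}]
\item If $0\le U_n\uparrow U$, then $\cC(U_n)\uparrow\cC(U)$.
\item If $U$ is an elementary function of orthonormal variables $x\in\R^n$, then
\[
\cC(U)=-\log\min_{v\in\R^n}\int e^{v\cdot x-U}\,d\g .
\]
For the minimizing $v$, the function $e^{\cC(U)+v\cdot x-U}$ is the density of a centered law attaining $\cC(U)$.
\item If $U$ is admissible and $\cC(U)<\infty$, then $\cC(U)$ is attained by a tame law satisfying \eqref{eq: BL}.
\item For $h$ with values in the interior of $J$, the cost $\cC_Z(N,J,h)$ is a supremum of jointly convex functions of the finite endpoints of $J$ and finitely many values of $h$.
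\end{enumerate}
\end{lem}

\begin{proof}
For (a), assume $\lim\cC(U_n)<\infty$ and let $\nu$ be a limit, as in (H3), of near-minimizers for $U_n$. Then $\nu$ is centered and $H(\nu)+\int U_j\,d\nu\le\lim\cC(U_n)$ for each $j$. Let $j\to\infty$.

In (b), the integral tends to infinity with $|v|$, since $U$ vanishes near $0$. At the minimum its gradient vanishes, so the probability density $p$ proportional to $e^{v\cdot x-U}$ is centered. For centered $\nu$,
\[
H(\nu)+\int U\,d\nu=H(\nu\,|\,p\g)-\log\int e^{v\cdot x-U}\,d\g,
\]
which proves (b). For (c), run the proof of (a) with these log-concave minimizers. For (d), by (a) it suffices to impose the constraint at finitely many points. For each $v$, the integral in (b) is then log-concave in the barriers, by Pr\'ekopa's theorem.
\end{proof}

\subsection{Decomposition of a GSP}

\begin{lem}\label{lem: approx}
Let $\delta>0$. There is a compactly supported function $\varphi$, smooth if $T=\R^d$, such that $g=\varphi*\xi$ satisfies
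\[
\Pro(|f-g|\le\delta\text{ on }D_N)\ge e^{-\delta N^d}\quad\text{for all large }N.
\]
The same bound holds with $X$ in place of $g$.
\end{lem}

\begin{proof}
Let $\beta_Z(\delta)=\limsup_N-N^{-d}\log\Pro(|Z|\le\delta\text{ on }D_N)$. By Royen's inequality, $\beta_{Z+Z'}(\delta+\delta')\le\beta_Z(\delta)+\beta_{Z'}(\delta')$, and the probability of a ball on $D_N$ is at least the product of the probabilities on unit cubes.

Suppose that $Z$ is an independent summand of $f$, with variance at most $\eta$ on a unit cube. Then
\begin{equation}\label{eq: small}
\Pro(|Z|\le\delta\text{ on that cube})\to1\quad\text{as }\eta\to0,\text{ uniformly in }Z.
\end{equation}
Indeed, by Anderson's inequality the modulus of continuity of $Z$ is stochastically smaller than that of $f$, so it is enough to control $Z$ on a finite net.

By \eqref{eq: small} we may discard parts of $\rho$ of small mass. Assume, then, that $w$ has bounded support and that $\rho_s$ is carried by a compact Lebesgue-null set $S$. Now $q$ lies in every Sobolev space. Approximate it by $\varphi$ in the Sobolev norm of order $d$, or in $\ell^2$ on the lattice. The Sobolev embedding makes $\E\sup_{D_1}|X-g|^2$ as small as we wish, and with it $\beta_{X-g}(\delta/2)$.

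It remains to show that $\beta_Y\equiv0$. Fix $\eta>0$ and divide the frequency space into cubes of side $\eta/N$. Only $o(N^d)$ of them meet $S$. Let $Y'$ be the conditional expectation of $Y$ given the values of its random spectral measure on these cubes. Then $Y=Y'\oplus Y''$, where $Y'$ has rank $n=o(N^d)$. The variance of $Y''$ on $D_N$ is $O(\eta^2)$, because $e^{i\lm\cdot t}$ varies by $O(\eta)$ on each cube. So $Y''$ is handled by \eqref{eq: small}. For $A>\delta$, scaling in $\R^n$ and the inequalities of Anderson and Royen give
\[
\Pro(|Y'|\le\delta\text{ on }D_N)\ge(\delta/A)^n\,\Pro(|Y'|\le A\text{ on }D_N)\ge e^{-o(N^d)}\,\Pro(|f|\le A\text{ on }D_1)^{N^d}.
\]
Let $A\to\infty$ and $\eta\to0$.
\end{proof}

Combining the lemma with Theorem \ref{thm: sub}, we get, for $N\ge N_0(\delta)$ and $h$ with values in the interior of $J$,
\begin{equation}\label{eq: comp}
\cC_g(N,J_\delta,h)\le\cC_f(N,J,h)+\delta N^d,\qquad \cC_f(N,J_\delta,h)\le\cC_g(N,J,h)+\delta N^d .
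\end{equation}
The same holds with $X$ in place of $g$. We denote by $R_0$ an integer larger than the diameter of the support of $\varphi$. Restrictions of $g$ to sets at mutual distances at least $R_0$ are independent.

\subsection{Two spectral observations}

\begin{obs}\label{obs: couple}
Let $\om,\om'$ be coupled random elements, depending on $N$, with tame laws and $\E|\om-\om'|^2=o(N^d)$. Then $\E\int_{D_N}|X(t,\om)-X(t,\om')|^2\,dt=o(N^d)$.
\end{obs}

\begin{proof}
Split $X$ according to the frequency sets $\{w\le A\}$ and $\{w>A\}$. Plancherel's identity for the first part, and tameness for the second, bound the expectation by
\[
2(2\pi)^dA\,\E|\om-\om'|^2+8N^d\int_{\{w>A\}}w .
\]
Let $N\to\infty$ and then $A\to\infty$.
\end{proof}

\begin{obs}\label{obs: blow}
Suppose that $\rho$ has intensity $\si\in[0,\infty)$ at the origin. Let $\chi\in C_c^\infty(\R^d)$ and $\chi^N=\chi(\cdot/N)$. Then $r*\chi^N-\si\chi^N\to0$ uniformly on $\{|t|\le AN\}$ for each $A$, and
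\[
N^{-d}\,\var\Big(\int\chi^Nf\Big)\to\si\int\chi^2 .
\]
\end{obs}

\begin{proof}
Write both quantities as integrals against $\rho$ and rescale $\lm$ by $N$. The functions $N^{-d}\widehat{\chi^N}(\lm/N)$ converge locally uniformly to $\widehat\chi$, with uniform rapid decay on the rescaled frequency domain. The rescaled measures converge vaguely and give mass $O(s^d)$ to centered balls of radius $s$.
\end{proof}

\section{The variational formula}\label{sec: var}

In this section we prove Theorem \ref{thm: var}.

\subsection{Existence of $F_J$}

Let $m$ be an interior point of $J$, at distance $p$ from its boundary. Then
\begin{equation}\label{eq: ball}
\cC_f(1,J,m)\le-\log\Pro(|f|\le p\text{ on }D_1)<\infty .
\end{equation}
Theorem \ref{thm: sub} and stationarity give $\cC_f(N,J,m)\le\lceil N/L\rceil^d\,\cC_f(L,J,m)$. Hence the limit \eqref{eq: F} exists and equals the infimum. By Lemma \ref{lem: cost}(d) it is jointly convex in $m$ and the finite endpoints of $J$. It is therefore continuous in these variables, and the convergence is locally uniform. Applying \eqref{eq: comp} with $X$ and letting $\delta\to0$ shows that $f$ and $X$ have the same $F_J$. Finally, $F$ is non-increasing, and $F(\infty)=0$ by \eqref{eq: ball}.

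\subsection{Lower bound on the probability}

Let $h$ satisfy $\|h\|_\rho<\infty$ and $\int_{D_{N+R}}F_{J_{-\ep}}(h)<\infty$, so that $h\in J_{-\ep}$ on $D_{N+R}$. Write $J'=J_{-\ep/2}$. If $J$ is bounded, put $k=h$. Otherwise put $k=\min(h,A)$, where $A>a+\ep$ satisfies $F_{J'}(A)\le\ep/3$. In both cases $k$ takes values in a fixed compact interval $I$ in the interior of $J'$.

Choose $L$ such that $\cC_f(L,J',m)\le L^d(F_{J'}(m)+\ep/3)$ for $m\in I$. For large $R$, independently of $h$, the function $k_R$ oscillates by at most $\ep/2$ on each cube $B\subset D_N$ of side $L$. For any $t\in B$, the event $\{f+k_R(t)\in J'\text{ on }B\}$ then implies $\{f+h_R\in J\text{ on }B\}$.

Tile $D_N$ by such cubes and $O(N^{d-1})$ unit cubes. Theorem \ref{thm: sub}, \eqref{eq: ball} and Jensen's inequality give, for large $N$,
\[
\cC_f(N,J,h_R)\le\int_{D_N}F_{J'}(k_R)+\frac\ep3N^d+O(N^{d-1})\le\int_{D_{N+R}}F_{J_{-\ep}}(h)+\ep N^d .
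\]
Using $h_R$ in \eqref{eq: split} proves the right inequality of the theorem.

\subsection{Upper bound on the probability}

The left inequality follows from \eqref{eq: split} and the next lemma, applied to the conditional mean.

\begin{lem}\label{lem: super}
Given $\ep>0$, every large $R$ has the following property. For all large $N$ and all continuous $h$ mapping $D_N$ into $J$,
\[
\cC_f(N,J,h)\ge\int_{D_{N-R}}F_{J_\ep}(h_R)-\ep N^d .
\]
\end{lem}

\begin{proof}
Let $\delta=\ep/4$ and take $g$ from Lemma \ref{lem: approx}. We choose $L$ large, and then $R$ much larger than $L$.

\step{I} By monotonicity in $J$ and \eqref{eq: comp}, $\cC_f(N,J,h)\ge\cC_g(N,J_{2\delta},h)-\delta N^d$. Put $\Gamma(x)=\cC_g(L,J_{2\delta},h(x+\cdot))$. As $x$ runs over a translate of $(L+R_0)\Z^d$, the restrictions of $g$ to the cubes $x+D_L$ are independent. Marginals of a centered law are centered. So (H1), averaged over the translates, gives
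\[
\cC_g(N,J_{2\delta},h)\ge(L+R_0)^{-d}\int_{D_{N-L}}\Gamma .
\]
Let $M=R-L$. By Lemma \ref{lem: cost}(d) and Jensen's inequality,
\[
\int_{D_{N-L}}\Gamma\ge\int_{D_{N-R}}\Gamma_M(y)\,dy\ge\int_{D_{N-R}}\cC_g\big(L,J_{2\delta},h_M(y+\cdot)\big)\,dy .
\]

\step{II} We claim that the last integrand is at least $L^d\big(F_{J_\ep}(h_R(y))-\delta\big)$. For $t\in D_L$, the cube $y+t+D_M$ lies inside $y+D_R$. If $J$ is bounded, it follows that $|h_M(y+t)-h_R(y)|\le\delta$ for large $R$. If $J=[a,\infty)$, fix $A$ with $F(A)\le\delta$. The claim is trivial when $h_R(y)-a>A$. Otherwise, for large $R$,
\[
h_M(y+t)-a\le(R/M)^d\,(h_R(y)-a)\le h_R(y)-a+\delta .
\]
In both cases the integrand is at least $\cC_g(L,J_{3\delta},h_R(y))$. By \eqref{eq: comp} this is at least $\cC_f(L,J_\ep,h_R(y))-\delta L^d$. The claim follows, since \eqref{eq: F} is an infimum.

\step{III} By \eqref{eq: ball}, $F_{J_\ep}$ is bounded on $J$. For large $L$, replacing $L^d/(L+R_0)^d$ by $1$ therefore costs at most $\delta N^d$. The total error is at most $3\delta N^d$.
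\end{proof}

\section{Exponents}\label{sec: exp}

\subsection{Existence and value: proof of Proposition \ref{prop: exist}}

Let $\vartheta(\ep)=\inf_m\{m^2/2\si+F_{J_\ep}(m)\}$. This function is finite and convex near $\ep=0$, hence continuous there. By Theorem \ref{thm: var} it suffices to show, for an arbitrary $J$, that $N^{-d}V_J(N)\to\vartheta(0)$. Fix $\eta>0$.

Let $m$ be an interior point of $J$. Take $\chi\in C_c^\infty$ equal to $1$ on $[0,1]^d$, with $\int\chi^2\le1+\eta$, and put $h=\frac m\si\,r*\chi^N$. By Observation \ref{obs: blow}, $h\to m$ uniformly on $D_N$ and $N^{-d}\|h\|_\rho^2\to\frac{m^2}\si\int\chi^2$. Hence $\limsup N^{-d}V_J(N)\le\vartheta(0)$.

Conversely, take $0\le\chi\le1$ supported in $(0,1)^d$, with $\int\chi\ge1-\eta$. Given $h$, let $m=\int\chi^Nh/\int\chi^N$. The inequalities of Cauchy--Schwarz and Jensen give
\[
\|h\|_\rho^2\ge\frac{(\int\chi^Nh)^2}{\var(\int\chi^Nf)}\ge(1-\eta-o(1))\frac{m^2}\si N^d,\qquad \int_{D_N}F_J(h)\ge(1-\eta-o(1))F_J(m)N^d .
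\]
Thus $\liminf N^{-d}V_J(N)\ge\vartheta(0)$. \qed

\subsection{First properties of $F$}

If $w\equiv0$, then $X=0$ and $F=0$ on $(0,\infty)$. The next claim gives another part of Proposition \ref{prop: F}; the rest is proved in Section \ref{sec: strict}. We denote by $\nu_{N,m}$ a minimizer for $\cC(X+m\ge0\text{ on }D_N)$ given by Lemma \ref{lem: cost}(c).

\begin{clm}\label{clm: F}
If $w\not\equiv0$, then $F$ is positive and strictly decreasing on $(0,\infty)$, and $F(0+)=\infty$.
\end{clm}

\begin{proof}
Suppose that $F(m)=0$. Couple $\nu_{N,m}$ with $\g$ by (H4). Observation \ref{obs: couple} then gives $\E_\g(X(0)+m)_-=0$, which is false. So $F$ is positive. Being convex with $F(\infty)=0$, it is strictly decreasing.

For some $c>0$ and all large $N$, the covariance operator of $X$ on $L^2(D_N)$ has $n\ge cN^d$ eigenvalues larger than $c$. Indeed, it dominates the operator with spectral density $\min(w,1)$. The latter has bounded norm, while its trace and the trace of its square are both of order $N^d$.

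Under $\nu_{N,m}$ we have $\E|X(t)|=2\E X(t)_-\le2m$ on $D_N$. By \eqref{eq: BL} and H\"older's inequality, $\E X(t)^2\le Cm^{2/3}$. So the $n$ standard Karhunen--Lo\`eve coordinates attached to these eigenvalues have average second moment $v\le C'm^{2/3}$. Gaussian laws maximize differential entropy for a given second moment, whence $H(\nu_{N,m})\ge\frac n2(\log\frac1v-1)$. Thus $F(0+)=\infty$.
\end{proof}

\subsection{Necessity: proof of Proposition \ref{prop: nec}}

Taking $h=0$ in Theorem \ref{thm: var} gives $\theta_{-1}\le F(1)$, so $w\not\equiv0$. We will show that at low levels the variational problem is almost linear, and that it detects
\[
v_N=\frac1N\var\Big(\int_{D_N}f\Big)=\frac1N\int|e_N|^2\,d\rho,\qquad e_N(\lm)=\int_{D_N}e^{i\lm t}\,dt .
\]

\step{I} There is $A$ such that $\rho([-s,s])\le As$ for all $s>0$. Otherwise $p_N=\rho([-\frac1N,\frac1N])$ satisfies $Np_N\to\infty$ along a subsequence. The function $h(t)=2Bp_N^{-1}\int_{|\lm|\le1/N}\cos(\lm t)\,d\rho$ is at least $B$ on $D_N$, and $\|h\|_\rho^2=4B^2/p_N=o(N)$. Theorem \ref{thm: var} then gives $\theta_0\le F(B)$ for all $B>0$, contradicting $\theta_0>0$. Since $|e_N(\lm)|\le\min(N,\pi/|\lm|)$, it follows also that $v_N$ is bounded.

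\step{II} We show that $v_N$ converges. Fix $B>1$ and put
\[
k(t)=\int_{|\lm|\le B/N}e^{-i\lm t}e_N(\lm)\,d\rho(\lm).
\]
By Step I,
\[
|k|\le AB,\qquad \|k\|_\rho^2=\int_{D_N}k=\int_{|\lm|\le B/N}|e_N|^2\,d\rho\ge N\big(v_N-O(A/B)\big).
\]

Let $F'$ be the right derivative of $F$, and let $\tau=1+B^{-2}$. By Claim \ref{clm: F}, $-F'$ is positive and decreases to zero. Hence the bounded intervals $I_j=\{\tau^{-j-1}<-F'\le\tau^{-j}\}$, $j\ge1$, cover a half-line. Their lengths are not summable, so $|I_j|>2AB\tau^{-j}$ for some $j$. Let $m$ be the midpoint of this interval and put $u=-F'(m)$. Then $|F'+u|\le u/B^2$ within distance $ABu$ of $m$, and so
\[
F(m+uk)\le F(m)-u^2k+u^2A/B .
\]
Use $h=uk$ in Theorem \ref{thm: var} and let $\ep\to0$. Since $\theta_{-m}$ exists,
\[
\theta_{-m}\le F(m)-\frac{u^2}2\limsup v_N+O(u^2A/B).
\]
On the other hand, for every $h$,
\[
\frac12\|h\|_\rho^2+\int_{D_N}F(m+\ep+h)\ge N(F(m)-u\ep)+\frac12\|h\|_\rho^2-u\int_{D_N}h\ge N\Big(F(m)-u\ep-\frac{u^2}2v_N\Big).
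\]
Hence $\theta_{-m}\ge F(m)-\frac{u^2}2\liminf v_N$. The two bounds give $\limsup v_N-\liminf v_N=O(A/B)$. As $B$ is arbitrary, $v_N$ has a finite limit $\si$.

\step{III} Let $\mu$ be a vague limit point of the measures $N\rho(\,\cdot\,/N)$, which are locally bounded by Step I. Step I also lets us pass to the limit in the integral defining $v_{\lfloor LN\rfloor}$. We get
\[
\int_\R\frac{2(1-\cos L\lm)}{\lm^2}\,d\mu(\lm)=\si L\qquad\text{for all }L>0 .
\]
The measure $\mu$ is symmetric, so uniqueness in the L\'evy--Khintchine formula gives $d\mu=\frac\si{2\pi}d\lm$. Thus $\rho$ has intensity $\si$. Finally, $P_1(N)\le\Pro(\int_{D_N}f\ge N)\le e^{-N/2v_N}$, so $\theta_1<\infty$ forces $\si>0$. \qed

\section{The conditioned process: positive intensity}\label{sec: cond}

Throughout this section $w\not\equiv0$, and $m>0$ is fixed. We first work with $X$ alone, so that laws are laws of the noise $\xi$. Sequences may be indexed by any sequence of integers $N\to\infty$.

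A sequence of centered laws $\nu_N$ is \emph{almost feasible} if $\E_{\nu_N}\int_{D_N}(X+m)_-=o(N^d)$. It is \emph{minimizing} if in addition the laws are tame and $H(\nu_N)\le(F(m)+o(1))N^d$. The sequence $\nu_{N,m}$ is minimizing.

\subsection{Construction of $Q_m$}

We first show that rare violations of the barrier save no entropy.

\begin{lem}\label{lem: soft}
An almost feasible sequence satisfies $H(\nu_N)\ge(F(m)-o(1))N^d$.
\end{lem}

\begin{proof}
Fix $\delta,\beta>0$, and let $g$ approximate $X$ as in Lemma \ref{lem: approx}. Put
\[
U_N=\beta\int_{D_N}(X+m)_-,\qquad U_N'=\beta\int_{D_N}(g+m+\delta)_- .
\]
These are admissible, as one sees by replacing the process with its averages over dyadic cubes. We have $U_N'\le U_N$ when $|X-g|\le\delta$ on $D_N$. So Theorem \ref{thm: sub} and (H1) give
\[
H(\nu_N)+o(N^d)\ge\cC(U_N)\ge\cC(U_N')-\delta N^d\ge\Big\lfloor\frac N{L+R_0}\Big\rfloor^d\cC(U_L')-\delta N^d .
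\]
By Lemma \ref{lem: cost}(a), $\cC(U_L')$ increases to $\cC_g(L,[0,\infty),m+\delta)$ as $\beta\to\infty$. For large $L$ this is at least $L^d(F(m+2\delta)-\delta)$, by \eqref{eq: comp}. Let $N\to\infty$, $\beta\to\infty$, $L\to\infty$ and $\delta\to0$, in this order.
\end{proof}

\begin{lem}\label{lem: limit}
There is a non-negative ergodic stationary process $Q_m$ of mean $m$ such that $X+m$ converges in the bulk to $Q_m$ along every minimizing sequence. Moreover, $\Pro(Q_m(0)<\eta)>0$ for every $\eta>0$.
\end{lem}

\begin{proof}
\step{I} Couple two minimizing sequences, indexed by the same integers, using (H4). The midpoint laws are almost feasible by convexity. Lemma \ref{lem: soft} and (H4) then give $\E|\om-\om'|^2=o(N^d)$. By Observation \ref{obs: couple}, the two processes differ by $o(1)$ in mean square, on average over $D_N$. It therefore suffices to prove convergence for $\nu_{N,m}$.

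\step{II} We compare different scales. Let $L\to\infty$ and $N/L\to\infty$. For $x\in D_{N-L}$, define a law $\nu^x$ as follows. Sample $\xi$ from $\nu_{N,m}$, keep $\xi(x+\cdot)$ on $D_L$, and use an independent white noise outside $D_L$. This law is tame. The resulting process $X^x$ satisfies
\begin{equation}\label{eq: resample}
\E\int_{D_L}|X^x(t)-X(x+t)|^2\,dt\le2\int_{D_L}\int_{T\setminus D_L}q(t-y)^2\,dy\,dt=o(L^d).
\end{equation}
So the laws $\nu^x$ are almost feasible on $D_L$, uniformly in $x$. By Lemma \ref{lem: soft}, $H(\nu^x)\ge(F(m)-o(1))L^d$ uniformly in $x$. On the other hand, (H1) averaged over translates of $L\Z^d$ gives
\[
\int_{D_{N-L}}H(\nu^x)\,dx\le L^dH(\nu_{N,m})=(F(m)+o(1))L^dN^d .
\]
Hence the laws $\nu^x$ are minimizing on $D_L$ for $x$ outside a set of volume $o(N^d)$. By Step I they can then be coupled closely with $\nu_{L,m}$.

Fix a test function $\psi$, and let $a_N(x)=\E_{\nu_{N,m}}\psi(X(x+\cdot)+m)$. The coupling and \eqref{eq: resample} show that the average of $|a_N(x+t)-a_L(t)|$ over $x\in D_{N-L}$ and $t\in D_L$ tends to zero. Substituting $y=x+t$, we obtain
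\begin{equation}\label{eq: cauchy}
(NL)^{-d}\int_{D_N}\int_{D_L}|a_N(y)-a_L(t)|\,dt\,dy\to0 .
\end{equation}
Comparing two large values of $L$ with a much larger $N$, we see that the averages of $a_L$ over $D_L$ form a Cauchy sequence. Let $a(\psi)$ be its limit. By \eqref{eq: cauchy} again, $N^{-d}\int_{D_N}|a_N-a(\psi)|\to0$.

\step{III} Second moments are uniformly bounded. So the numbers $a(\psi)$ define consistent, translation invariant finite-dimensional laws of a non-negative process $Q_m$ with mean $m$.

Let $\psi_L$ be the average of the translates of $\psi$ by $D_L\cap\Z^d$, and let $r_X$ be the covariance of $X$. As a function of the noise,
\[
\mathrm{Lip}(\psi_L)^2\le C_\psi L^{-2d}\sum_{x,y\in D_L\cap\Z^d}|r_X(x-y)| .
\]
This tends to zero by the Riemann--Lebesgue lemma. The variance bound in \eqref{eq: BL} passes to $Q_m$, so $\var\psi_L(Q_m)\to0$. Thus $Q_m$ is ergodic.

Finally, suppose that $Q_m(0)\ge\eta$ almost surely, with $0<\eta<m$. Then $\nu_{N,m}$ is almost feasible for the value $m-\eta$. Lemma \ref{lem: soft} gives $F(m)\ge F(m-\eta)$, contrary to Claim \ref{clm: F}.
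\end{proof}

\subsection{Stability with respect to the barrier}

The singular component of $f$ will act on $X$ as a moving barrier. We now show that a barrier which is not flat has a strictly higher cost.

Let $-u$ be a subgradient of $F$ at $m$, so that $u>0$. Call $(\nu,h)$ a \emph{pair} if $\nu$ is centered, $h$ is continuous, and $X+h\ge0$ on $D_N$ holds $\nu$-almost surely. Taking expectations shows that $h\ge0$ on $D_N$. Define
\[
\Delta_N(\nu,h)=N^{-d}\Big(H(\nu)+u\int_{D_N}(h-m)\Big)-F(m).
\]
We have $F(y)\ge F(m)-u(y-m)$ and $\int_{D_{N-R}}h_R\le\int_{D_N}h$. So Lemma \ref{lem: super} gives
\begin{equation}\label{eq: tangent}
\Delta_N(\nu,h)\ge-o(1)\qquad\text{uniformly over all pairs.}
\end{equation}

\begin{lem}\label{lem: stab}
Let $(\nu_N,h^N)$ be pairs with $\nu_N$ tame and $\Delta_N(\nu_N,h^N)\to0$. Then $\int_{D_N}|h^N-m|=o(N^d)$, and the sequence $\nu_N$ is minimizing.
\end{lem}

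\begin{proof}
Couple $\nu_N$ with $\nu_{N,m}$ by (H4), and call the two processes $X$ and $X^*$. The midpoint law forms a pair with $(h^N+m)/2$. By \eqref{eq: tangent}, (H4) and Observation \ref{obs: couple},
\begin{equation}\label{eq: close}
\E\int_{D_N}|X-X^*|=o(N^d).
\end{equation}
Since $X^*+m\ge0$, the sequence $\nu_N$ is almost feasible. Lemma \ref{lem: soft} and the assumption on $\Delta_N$ now give $\int_{D_N}(h^N-m)\le o(N^d)$.

Since $X+h^N\ge0$, \eqref{eq: close} also gives $\E\int_{D_N}(X^*+h^N)_-=o(N^d)$. Fix $\eta>0$. By Lemma \ref{lem: limit}, $\E(X^*(x)+m-\eta)_-\ge c(\eta)>0$ for $x$ outside a set of volume $o(N^d)$. Hence $\{h^N\le m-\eta\}$ has volume $o(N^d)$. As $h^N\ge0$ and $\eta$ is arbitrary, $\int_{D_N}(h^N-m)_-=o(N^d)$.

The two estimates give the first assertion. The definition of $\Delta_N$ then gives $H(\nu_N)=(F(m)+o(1))N^d$.
\end{proof}

\subsection{Convergence: proof of Theorem \ref{thm: cond}}

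By Claim \ref{clm: F}, the minimum in \eqref{eq: theta} is attained at a unique $m>0$. Put $u=(\ell+m)/\si$. Then $-u$ is a subgradient of $F$ at $m$, and $\theta_\ell=\frac12\si u^2+F(m)$.

Let $\mu$ be the conditioned law and $k$ its mean. Expectations below refer to $\mu$. Let $\zeta$ be the noise generating $Y$, let $\nu_\zeta$ be the centered translate of the conditional law of $\xi$ given $\zeta$, and put $h^\zeta=\E[f\,|\,\zeta]-\ell$. Then $(\nu_\zeta,h^\zeta)$ is a pair. The law $\nu_\zeta$ is tame, since it comes from conditioning a Gaussian measure on an intersection of half-spaces. By (H1), (H2) and Proposition \ref{prop: exist},
\begin{equation}\label{eq: one}
\frac12|k|^2+\E H(\nu_\zeta)\le H(\mu)=(\theta_\ell+o(1))N^d .
\end{equation}

By Observation \ref{obs: blow} and a diagonal choice, there are cubes $D'\subset D_N$ of integer side $N'\sim N$, and functions $\mathbf 1_{D'}\le\chi\le\mathbf 1_{D_N}$, with $\var_\g(\int\chi f)=(\si+o(1))N^d$. Since $f\ge\ell$ on $D_N$, the Cauchy--Schwarz inequality gives
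\begin{equation}\label{eq: two}
u\,\E\int_{D'}h^\zeta\le u\int\chi\,(\E f-\ell)\le\frac12|k|^2+\Big(\frac12\si u^2-u\ell+o(1)\Big)N^d .
\end{equation}
Add \eqref{eq: one} and \eqref{eq: two}, and use $\si u^2=u(\ell+m)$. After translating $D'$ to $D_{N'}$, we find that $\E\Delta_{N'}(\nu_\zeta,h^\zeta)\le o(1)$.

In view of \eqref{eq: tangent}, $\Delta_{N'}(\nu_\zeta,h^\zeta)\to0$ uniformly on a set of $\zeta$ of probability $1-o(1)$. On this set, Lemmas \ref{lem: stab} and \ref{lem: limit} show that $X+h^\zeta$ under $\nu_\zeta$ converges in the bulk to $Q_m$. This is the conditional law of $f-\ell$ given $\zeta$. Averaging over $\zeta$ completes the proof. \qed

\subsection{Strict inequalities: end of the proof of Proposition \ref{prop: F}}\label{sec: strict}

Suppose that $F$ is affine on $[m,m']$ with slope $-u$. Then $\Delta_N(\nu_{N,m'},m')\to0$, and Lemma \ref{lem: stab} gives $m'=m$. So $F$ is strictly convex.

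We turn to monotonicity. The case $w\equiv0$ is covered by Claim \ref{clm: F}. Otherwise let $Z$ be independent of $X$, with spectral density $\widetilde w-w$ and noise $\zeta$. Suppose that $\widetilde F(m)\le F(m)$. Let $\nu$ be a tame minimizer for $\cC(X+Z+m\ge0\text{ on }D_N)$. Under $\nu$, let $\pi$ be the law of $\zeta$, and let $k_\zeta$ and $\nu_\zeta$ be the mean and the centered translate of the law of $\xi$ given $\zeta$. Then
\[
H(\nu)=H(\pi)+\tfrac12\E|k_\zeta|^2+\E H(\nu_\zeta).
\]
The function $h^\zeta=m+Z+X(\cdot,k_\zeta)$ has mean $m$ and forms a pair with $\nu_\zeta$. By \eqref{eq: tangent}, both $H(\pi)$ and $\E|k_\zeta|^2$ are $o(N^d)$, and $\Delta_N(\nu_\zeta,h^\zeta)\to0$ in probability.

Replace $h^\zeta$ by $h^\zeta+1/N$, and $\nu_\zeta$ by the tame minimizer for this barrier. Lemma \ref{lem: stab} then gives
\[
N^{-d}\int_{D_N}|Z+X(\cdot,k_\zeta)|\to0\quad\text{in probability.}
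\]
The law of $k_\zeta$ is tame, so Observation \ref{obs: couple}, applied to $k_\zeta$ and $0$, lets us drop the term $X(\cdot,k_\zeta)$. By (H4) and the same observation, we may also replace $\pi$ by $\g$. But under $\g$ the variables $N^{-d}\int_{D_N}|Z|$ are bounded in $L^2$ and have a fixed positive mean. This is a contradiction. \qed

\section{The conditioned process: zero intensity}\label{sec: van}

Here $T=\Z^d$. Let $n=N^d$, let $K_N$ be the covariance matrix of $f$ on $D_N$, and let $h=\E f_N$, regarded as a positive vector indexed by $D_N$. If a random vector $G$ has differential entropy $S(G)$, then its relative entropy with respect to the centered Gaussian law with covariance $K$ is
\begin{equation}\label{eq: relent}
-S(G)+\tfrac12\log\det(2\pi K)+\tfrac12\E\,G^\top K^{-1}G .
\end{equation}
Among non-negative vectors with mean $h$, independent exponential variables have the largest differential entropy, namely $\sum(1+\log h)$. We will show that $f_N$, after a slight smoothing, almost attains this value.

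\subsection{Universality: proof of Theorem \ref{thm: van}}

\step{I} The positive orthant is a cone, so conditioning on it does not change the law of $f^\top K_N^{-1}f$. Hence $h^\top K_N^{-1}h\le n$. For smooth $\chi\ge0$ supported in $(0,1)^d$, the Cauchy--Schwarz inequality and Observation \ref{obs: blow} give $\sum\chi^Nh=o(n)$. So for each $\eta>0$ we have $h\le\eta$ at all but $o(n)$ sites.

Let $\Sigma$ be the covariance matrix of $Z=f/h$ under $\g$. Apply Szeg\H o's eigenvalue distribution theorem to the symbol $\min(w,1)$, which is positive almost everywhere. It shows that the proportion of eigenvalues of $K_N$ below $\eta$ tends to zero as $N\to\infty$ and then $\eta\to0$.

Consider the vectors $v$ supported on $\{h\le\eta\}$ for which $v/h$ is orthogonal to the corresponding eigenvectors. They satisfy $v^\top\Sigma v\ge\eta|v/h|^2\ge|v|^2/\eta$. Thus, for every $A$, only $o(n)$ eigenvalues of $\Sigma$ lie below $A$, and
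\begin{equation}\label{eq: trace}
\mathrm{tr}\,(\Sigma+\ep^2I)^{-1}=o(n)\qquad\text{for every }\ep>0 .
\end{equation}

\step{II} Fix a small $\delta>0$. Put $\ep=\delta^2$ and $\Lambda=\frac12\log\det\big(2\pi(\Sigma+\ep^2I)\big)$. Let $W$ be an independent standard Gaussian vector, and let $G=f_N/h+\ep W$.

By the remark following \eqref{eq: split}, $\cC(Z\ge-1)$ is the relative entropy of $f_N/h-1$ with respect to $Z$. Adding $\ep W$ to both can only decrease it. So \eqref{eq: relent} gives
\[
\cC(Z\ge-1)\ge-S(G)+\Lambda .
\]
In the other direction, Theorem \ref{thm: sub} gives
\[
\cC(Z\ge-1)\le\cC(Z+\ep W\ge\delta-1)-n\log\Pro(|W_1|\le1/\delta).
\]
Test the centered cost on the right with the vector $(1-\delta)(E-1)$, where $E$ has independent standard exponential coordinates. By \eqref{eq: relent} and \eqref{eq: trace}, that cost is at most $-n(1+\log(1-\delta))+\Lambda+o(n)$. The determinants cancel, and we get
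\[
S(G)\ge n(1-O(\delta))-o(n).
\]

\step{III} Let $p(y)=(1+\delta)^{-1}\exp(-y_+-y_-/\delta)$, a probability density on $\R$. Each coordinate of $G$ has $\E G_+\le1+\ep$ and $\E G_-\le\ep$. Hence the relative entropy of $G$ with respect to $p^{\otimes n}$ is at most
\[
-S(G)+n\big(\log(1+\delta)+1+\ep+\delta\big)\le O(\delta)n+o(n).
\]
Fix a finite window. By superadditivity of relative entropy and Pinsker's inequality, the law of $G$ on a translate of the window is at total variation distance $O(\sqrt\delta)+o(1)$ from the product law, on average over translates. Letting $N\to\infty$ and then $\delta\to0$ proves the theorem. \qed

\subsection{Two-term asymptotics: proof of Proposition \ref{prop: two}}

For positive vectors $y,u$, put
\[
\Psi(y)=\tfrac12y^\top K_N^{-1}y-\sum(1+\log y),\qquad \Psi^*(u)=\sum\log u-\tfrac12u^\top K_Nu .
\]
Then
\begin{equation}\label{eq: dual}
\Psi(y)-\Psi^*(u)=\tfrac12(y-K_Nu)^\top K_N^{-1}(y-K_Nu)+\sum\big(uy-1-\log(uy)\big)\ge0 .
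\end{equation}
The minimizer $y^*$ of $\Psi$ satisfies $y^*=K_Nu^*$, where $u^*=1/y^*$. Hence $\min\Psi=\max\Psi^*=\Psi^*(u^*)$, and $y^{*\top}K_N^{-1}y^*=u^{*\top}K_Nu^*=N$.

\step{I} We prove \eqref{eq: szego}. By the Szeg\H o--Kolmogorov theorem \cite{GS}, $(\det K_L)^{1/L}$ decreases to $s^2$. Applying \eqref{eq: relent} to $f_N$, we get
\[
-\log P_0(N)\ge\Psi(h)+\tfrac N2\log(2\pi s^2).
\]

Since $\si=0$ and $d=1$, we have $\var(\sum_{D_N}f)=o(N)$. So $\sum y^*=o(N)$, by the Cauchy--Schwarz inequality. Put $z=\min(y^*,1)$. Then $\sum z^2=o(N)$ and $\sum\log z=\sum\log y^*+o(N)$. By \eqref{eq: split},
\[
-\log P_0(N)\le\tfrac N2+\cC(f+z\ge0\text{ on }D_N).
\]
Cut $D_N$ into blocks of length $L$ and one shorter block, and apply Theorem \ref{thm: sub}. In each block, test the cost with $z(E-1)$. By \eqref{eq: relent},
\[
\cC(f+z\ge0\text{ on }D_N)\le-\sum(1+\log z)+\frac N{2L}\log\det(2\pi K_L)+C_L\Big(1+\sum z^2\Big).
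\]
Letting $N\to\infty$ and then $L\to\infty$ gives \eqref{eq: szego}. It also gives
\begin{equation}\label{eq: near}
\Psi(h)\le\max\Psi^*+o(N).
\end{equation}

\step{II} Now assume the power law. Put $b_N=c^{-1/2}N^{\al/2}$ and $M_N=N^{-1}\max\Psi^*-\log b_N$. We first show that $\liminf M_N\ge\kappa_\al$.

Fix an integer $p>\al+2$. Call $U$ \emph{regular} if $U(t)=U_0(t)+\eta\,(t(1-t))_+^p$, with $\eta>0$ and $0\le U_0\in C_c^\infty(0,1)$. Any competitor of finite value is an $L^2$ limit of regular functions whose values converge to its value. To see this, fix $\eta$, obtain $U_0$ by contracting the competitor towards $\frac12$ and mollifying, and then let $\eta\to0$.

For regular $U$, put $u(x)=b_NU\big((x+\frac12)/N\big)$. The Riemann sums of $\log U$ converge. The Fourier series of $u$ is $O\big(b_NN(1+N|\lm|)^{-p}\big)$ on $[-\pi,\pi]$. So frequencies away from $0$ are negligible, and dominated convergence gives $N^{-1}u^\top K_Nu\to\cE(U)$. Therefore
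\begin{equation}\label{eq: test}
N^{-1}\Psi^*(u)-\log b_N\to\int_0^1\log U-\tfrac12\cE(U).
\end{equation}

\step{III} For the reverse bound, consider the measures $\mu_N=(Nb_N)^{-1}\sum u^*(x)\delta_{x/N}$ on $[0,1]$. Since $u^{*\top}K_Nu^*=N$, for each fixed $B$ we have
\[
\frac1{2\pi}\int_{|\lm|\le B}|\lm|^\al|\widehat\mu_N(\lm)|^2\,d\lm\le1+o(1).
\]
The total masses are therefore bounded, because $|\widehat\mu_N(\lm)|\ge\frac12\mu_N([0,1])$ for $|\lm|\le1$. Pass to a subsequence which realizes $\limsup M_N$ and along which $\mu_N$ converges weakly. The limit has a density $U\in L^2$ with $\cE(U)\le1$.

For a positive continuous function $v$ on $[0,1]$, the inequality $\log y\le vy-1-\log v$ gives
\[
\limsup M_N\le\int_0^1(vU-1-\log v)-\tfrac12 .
\]
The infimum of the integral over $v$ is $\int_0^1\log U$. Hence $\limsup M_N\le\int_0^1\log U-\frac12\cE(U)\le\kappa_\al$. So $M_N\to\kappa_\al$, and $U$ is a maximizer. It is unique by strict concavity. Together with \eqref{eq: szego}, this proves the expansion of $\log P_0(N)$.

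\step{IV} Let $U$ be regular, within $\ep$ of $U_\al$ in $L^2$, and of value at least $\kappa_\al-\ep$. Define $u$ as in Step II. By \eqref{eq: dual}, \eqref{eq: near} and \eqref{eq: test},
\[
\sum\big(uh-1-\log(uh)\big)\le(\ep+o(1))N .
\]
As $\ep$ is arbitrary and $U_\al>0$ almost everywhere, $b_NU_\al(x/N)h(x)\to1$ at all but $o(N)$ sites. Theorem \ref{thm: van} completes the proof. \qed

\section{Proof of the correlation inequality}\label{sec: corr}

The next lemma, in the case $v=0$, is due to Nakamura and Tsuji \cite{NT}. We need an additional linear factor, and obtain it from Royen's inequality. The doubling argument goes back to Ball, and is used for related inequalities in \cite{NT,MNT}.

\begin{lem}\label{lem: NT}
Let $p_1,p_2$ be log-concave functions on $\R^n$ such that $p_1\g$ and $p_2\g$ are centered probability measures. Then, for every $v\in\R^n$,
\[
I(p_1,p_2,v):=\int p_1p_2\,e^{v\cdot x}\,d\g\ge1 .
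\]
\end{lem}

\begin{proof}
Let $p^{[j]}$ denote the density, with respect to $\g$, of $j^{-1/2}$ times the sum of $j$ independent samples from $p\g$. By rotation invariance of $\g\otimes\g$,
\[
p_i^{[2]}(x)=\int A_i(x,y)\,d\g(y),\qquad A_i(x,y)=p_i\Big(\frac{x+y}{\sqrt2}\Big)\,p_i\Big(\frac{x-y}{\sqrt2}\Big).
\]
By Pr\'ekopa's theorem, $p_i^{[2]}$ is log-concave. For fixed $x$, the functions $A_i(x,\cdot)$ are even and log-concave. Rotation invariance, and Royen's inequality in the variable $y$, give
\[
I(p_1,p_2,v)^2=\iint A_1A_2\,e^{\sqrt2\,v\cdot x}\,d\g(y)\,d\g(x)\ge I\big(p_1^{[2]},p_2^{[2]},\sqrt2\,v\big).
\]
Iterating, we have $I(p_1,p_2,v)^j\ge I\big(p_1^{[j]},p_2^{[j]},\sqrt j\,v\big)$ whenever $j$ is a power of $2$.

The laws $p_i\g$ are centered, and have bounded Lebesgue densities and finite variances. By the local central limit theorem, the Lebesgue densities of their normalized sums converge uniformly to non-degenerate Gaussian densities. So $p_i^{[j]}\ge c>0$ on the unit ball for all large $j$. Consequently $I(p_1,p_2,v)^j\ge c'e^{-|v|\sqrt j}$. Take $j$-th roots and let $j\to\infty$.
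\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sub}]
By Lemma \ref{lem: cost}(a), we may assume that $U_1,U_2$ are elementary functions of the same orthonormal variables $x\in\R^n$. By Lemma \ref{lem: cost}(b), there are $v_1,v_2$ such that $p_i=e^{\cC(U_i)+v_i\cdot x-U_i}$ satisfy the hypotheses of Lemma \ref{lem: NT}. For every $v$,
\[
\int e^{v\cdot x-U_1-U_2}\,d\g=e^{-\cC(U_1)-\cC(U_2)}\,I(p_1,p_2,v-v_1-v_2)\ge e^{-\cC(U_1)-\cC(U_2)} .
\]
Minimize over $v$ and apply Lemma \ref{lem: cost}(b) to $U_1+U_2$.
\end{proof}

\end{document}
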